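\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cD{\mathcal D}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cA{\mathcal A}\def\cN{\mathcal N}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\Db{\mathrm D^{\mathrm b}}\def\Kn{\mathrm K_{\mathrm{num}}}\def\Geo{\mathrm{Geo}}
\def\RHom{\mathrm R\mathcal Hom}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Pic}{Pic}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Homotopy Types of Stability Manifolds\\ of Projective Varieties}
\author{Claude}
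\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite connected CW complex is homotopy equivalent to a connected component of the space of numerical Bridgeland stability conditions on a smooth complex projective threefold with ample canonical bundle. The same holds in each higher dimension. In particular, every finitely presented group is the fundamental group of such a component.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth complex projective variety. The stability conditions on $\Db(X)$ that have the support property for the full numerical Grothendieck group form a complex manifold $\Stab(X)$ \cite{Bri07}. Bridgeland asked whether spaces of stability conditions are contractible \cite{Bri09}. This is true for curves \cite{Bri07,Oka06,Mac07}. It is also true for the principal component of a K3 surface of Picard rank one \cite{BB17} and of the projective plane \cite{Li17}.

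It is now known to fail in general. The manifold $\Stab(X)$ can be disconnected \cite{Nor26,OY26}, and a component can have nontrivial homotopy groups in every positive degree \cite{Arr26}. The latter paper raises the question of which homotopy types occur among the components. We show that all finite ones do.

\begin{theorem}[Theorem \ref{thm:main}, Corollary \ref{cor:groups}]
Let $K$ be a finite connected CW complex and let $n\geq3$. There is a smooth projective variety $X$ of dimension $n$ with ample canonical bundle such that a connected component of $\Stab(X)$ is homotopy equivalent to $K$. In particular, every finitely presented group is the fundamental group of a component of the stability manifold of a smooth projective threefold.
\end{theorem}

\textbf{Outline of the construction:} The variety $X$ has a morphism to a product of elliptic curves that contracts finitely many disjoint reducible conics and is quasi-finite elsewhere. Every stability condition restricts to the objects supported on finitely many fibres, which we call vertical. In Section 1 we show that this restriction is a homotopy equivalence over any component that meets its image and satisfies a mild bound on masses (Theorem \ref{thm:vertical}).

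Each conic carries a heart with three simple objects, two of which span a wild Kronecker quiver. The slopes of its semistable representations are dense in an interval, so the support property prevents the central charge from reaching a certain real hypersurface. We prescribe the numerical relations among the conics so that these hypersurfaces enclose a region with the homotopy type of $K$. This gives a whole component of vertical stability conditions (Proposition \ref{prop:component}).

It remains to extend one point of this component to $\Db(X)$. We pass to a cyclic \'etale cover of large degree, on which the numerical relations hold only between sums over orbits. There one conic can be deformed while the rest of its orbit compensates. In this way the pulled-back vertical stability condition is joined to a geometric one. It therefore extends, and an invariant extension descends to $X$ (Proposition \ref{prop:exist}).

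\textbf{Related works:} The closest result is that of \cite{Arr26}, which realizes universal abelian covers of complements of hyperplane arrangements in stability manifolds of varieties, using small resolutions of nodal threefolds. Non-aspherical stability spaces coming from strata of differentials were found in \cite{CHQY26}.

Restriction to fibres over an abelian variety, and the uniqueness statement that accompanies it, are due to Fu--Li--Zhao \cite{FLZ22} and Li--Macr\`i--Perry--Stellari--Zhao \cite{LMP25}, building on Polishchuk \cite{Pol07}. We include proofs in the form we need. Increasing the volume of a base curve goes back to Liu \cite{Liu21}, and surfaces fibred over curves of positive genus are treated in \cite{Fib26}. We have had access only to excerpts of \cite{Arr26,Fib26}, and the tools of Section 1 may overlap with theirs. The local hearts of Section 2 are twists of Bridgeland's perverse hearts \cite{Bri02}, used as in \cite{Tod08}. Excluding boundary points by semistable classes that accumulate on the kernel of the central charge is the argument of \cite[Proposition 3.8]{Li17} along the Le Potier curve. The encoding of $K$ in Section 3.1 is in the spirit of Mn\"ev's universality theorem \cite{Mne88}, which we do not use. We do use the recent existence theorem for stability conditions, stated as Theorem \ref{thm:known}.

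\textbf{Open questions:} Does the theorem hold for surfaces? Our construction needs numerical relations among disjoint contracted curves, which the Hodge index theorem forbids in dimension two. It is also natural to ask which homotopy types occur for the component containing the large volume limit.

\section*{Notations}
We work over $\C$, and all functors are derived. For a smooth projective variety $Y$, the numerical Grothendieck group $\Kn(Y)$ is a ring, and $p$ denotes the class of a point. For a central charge $Z$ and $g\in\Kn(Y)_\C$, we write $Z\circ g$ for $v\mapsto Z(gv)$. All stability conditions $\sigma=(Z,\cP)$ satisfy the support property. The mass $m_\sigma(F)$ is the sum of $|Z|$ over the Harder--Narasimhan (HN) factors of $F$, and
\[
\|W\|_\sigma=\sup\{|W(F)|/|Z(F)| : F\neq0 \text{ is $\sigma$-semistable}\}.
\]

\section{Vertical stability conditions}

\subsection{Review: Deformations and masses}
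We use the following standard facts. See \cite[\S\S6--8]{Bri07} and \cite[\S9]{Bri08}, and \cite{Ike21} for (S1).
\begin{itemize}
\item[(S1)] For an exact triangle $F'\to F\to F''$ we have $m_\sigma(F)\leq m_\sigma(F')+m_\sigma(F'')$.
\item[(S2)] The space of stability conditions is Hausdorff, and $\sigma\mapsto Z$ is a local homeomorphism. It has a continuous section through $\sigma$ over the ball $\{Z+W:\|W\|_\sigma\leq\frac14\}$. The slicing of any $\sigma'$ in this section has distance less than $\frac18$ from that of $\sigma$. With (S1), this gives $m_{\sigma'}\leq2m_\sigma$.
\item[(S3)] Semistability of a fixed object is a closed condition, and stability is an open condition. On a compact subset of a connected component, the mass functions are uniformly comparable, and the masses of nonzero objects have a positive lower bound.
\end{itemize}

\subsection{Restriction to the fibres}
Throughout Sections 1 and 2, $Y$ is a smooth connected projective variety of dimension $n\geq3$, and
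\[
\pi=(\pi_1,\dots,\pi_n)\colon Y\to A=E_1\times\dots\times E_n
\]
is a morphism to a product of elliptic curves. We assume that $\pi$ is quasi-finite outside a projective curve $\Gamma\subset Y$ with $\pi(\Gamma)$ finite.

Let $\cD_k\subset\Db(Y)$ consist of the objects whose support has finite image in $E_1\times\dots\times E_k$. Thus $\cD_0=\Db(Y)$. The category $\cD_v=\cD_n$ of \emph{vertical} objects is the orthogonal sum of the categories supported on the connected components of $\Gamma$ and at the points of $Y\setminus\Gamma$. Let $\Lambda_v(Y)\subset\Kn(Y)$ be the subgroup generated by vertical objects. Let $\Stab_v(Y)$ be the space of stability conditions on $\cD_v$ with respect to $\Lambda_v(Y)$.

The class $\ell_k=[\pi_k^*\cO_y]\in\Kn(Y)$ does not depend on $y\in E_k$. It satisfies $\ell_k^2=0$ and $\ell_k\Lambda_v(Y)=0$.

\begin{lemma}\label{lem:restrict}
Let $\sigma=(Z,\cP)\in\Stab(Y)$.
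\begin{enumerate}
\item The HN factors of an object of $\cD_k$ lie in $\cD_k$.
\item If $0\neq F\in\cP(\phi)$ and $y\in E_k$, then $F\otimes\pi_k^*\cO_y\in\cP[\phi,\phi+1]$. In particular, $\Im\big(Z(\ell_k[F])/Z(F)\big)\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[\S3.5]{Pol07}, tensoring by $\Pic^0(Y)$ fixes $\sigma$.

(1) We claim that the support of $F$ has finite image in $E_k$ if and only if $F\otimes\pi_k^*L\cong F$ for all $L\in\Pic^0(E_k)$. This suffices, since the second condition passes to HN factors. If the image is finite, $L$ is trivial near it. Conversely, the cohomology sheaves of $\pi_{k*}(F\otimes\cO_Y(d))$ are invariant under $\Pic^0(E_k)$, and taking determinants shows that they are torsion. For $\cO_Y(1)$ ample and $d\gg0$, their supports cover the image of the support of $F$.

(2) Suppose that $\cG\in\Db(E_k)$ satisfies $H^j(E_k,\cG\otimes L)=0$ for all $j\leq0$ and all $L\in\Pic^0(E_k)$. The complex $\cG$ is the sum of its shifted cohomology sheaves. Those in negative degrees have zero Fourier--Mukai transform, so they vanish. The one in degree zero has no sections, so it is locally free. Hence $\cG\otimes\cO_y$ lies in degrees $\geq0$.

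For $F'\in\cP(>\phi+1)$, this applies to $\cG=\pi_{k*}\RHom(F',F)[1]$ and gives $\Hom(F',F\otimes\pi_k^*\cO_y)=0$. For $F'\in\cP(<\phi)$, it applies to $\cG=\pi_{k*}\RHom(F,F')$. Since $\cO_y^\vee=\cO_y[-1]$, it gives $\Hom(F\otimes\pi_k^*\cO_y,F')=0$.
\end{proof}

We obtain a continuous restriction map
\[
\rho\colon\Stab(Y)\to\Stab_v(Y).
\]
Every point of $\Stab_v(Y)$ has $Z(p)\neq0$, because for $x\notin\Gamma$ the HN factors of $\cO_x$ are supported at $x$.

\begin{lemma}[cf.\ {\cite[Proposition 3.5]{LMP25}}]\label{lem:unique}
If $\sigma,\sigma'\in\Stab(Y)$ have the same central charge and $\rho(\sigma)=\rho(\sigma')$, then $\sigma=\sigma'$.
\end{lemma}
\begin{proof}
Assume that the slicings $\cP,\cP'$ agree on $\cD_k$. We show that they agree on $\cD_{k-1}$, and work inside this category.

Let $F\in\cP(\phi)$ and $F'\in\cP'(\psi)$ with $\phi>\psi+1$, and put $\cG=\pi_{k*}\RHom(F,F')$. By Lemma \ref{lem:restrict}, the complex $\mathrm R\Hom(F\otimes\pi_k^*\cO_y,F'\otimes\pi_k^*\cO_y)$ lies in positive degrees. It has the derived fibre of $\cG$ at $y$ as a summand. As $y$ is arbitrary, $\cG$ lies in positive degrees, so $\Hom(F,F')=0$. Together with the symmetric statement, this shows that the two slicings have distance at most $1$.

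Now let $F\in\cP(\phi)$, and let $F'\to F\to F''$ be the triangle in which $F'\in\cP'(\psi)$ is the first $\sigma'$-HN factor. Then $F''[-1]\in\cP'(<\psi-1)\subset\cP(<\psi)$. If $\psi>\phi$, it follows that $F'\in\cP[\psi-1,\psi)$. This is impossible, since $Z(F')$ has phase $\psi$. Thus $\cP(\leq\phi)\subset\cP'(\leq\phi)$ for all $\phi$, and symmetry gives equality.
\end{proof}

\subsection{Increasing the volume of the base}

\begin{lemma}\label{lem:flow}
For $\sigma=(Z,\cP)\in\Stab(Y)$, the ray $Z_t=Z\circ(1-it\ell_k)$, $t\geq0$, lifts to a path $\sigma_t$ starting at $\sigma$. Moreover, $\|Z_t\circ\ell_k\|_{\sigma_t}\leq1/t$ for $t>0$.
\end{lemma}
\begin{proof}
We follow a quadratic inequality through the walls, as in \cite[Appendix A]{BMS16}. Call a class $v$ \emph{good at time $t$} if $Z_t(v)\neq0$ and $r_t(v)=Z(\ell_kv)/Z_t(v)$ lies in the convex set $\{r:\Im r\geq t|r|^2\}$. A sum of good classes of the same phase is good. For $t\geq s$ we have
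\begin{equation}\label{eq:flow}
Z_t(v)=Z_s(v)\big(1-i(t-s)r_s(v)\big),\qquad r_t(v)^{-1}=r_s(v)^{-1}-i(t-s),
\end{equation}
the second formula when $r_s(v)\neq0$. So a good class remains good at later times. By Lemma \ref{lem:restrict}, all $\sigma$-semistable classes are good at time $0$.

Suppose that the lift exists on $[0,t_1]$ and that some $\sigma_{t_1}$-semistable object is not good. Then one of its stable factors $F_1$ is not good. Let $t_2$ be minimal such that $F_1$ is stable on $(t_2,t_1]$. At time $t_2$ the object $F_1$ is semistable and not good. Hence $t_2>0$, and $F_1$ has a proper stable factor $F_2$ that is not good at time $t_2$. Let $\mu>0$ be a lower bound for the masses on $[0,t_1]$. Since $\Im r_{t_2}(F_1)\geq0$, formula \eqref{eq:flow} gives
\[
|Z_{t_2}(F_2)|\leq|Z_{t_2}(F_1)|-\mu\leq|Z_{t_1}(F_1)|-\mu .
\]
This step can be repeated indefinitely, which is absurd.

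So all semistable classes are good, and the norm bound holds as long as the lift exists. By (S2), a lift on $[0,t]$ then extends to $[0,5t/4]$.
\end{proof}

These paths are integral curves of vector fields on $\Stab(Y)$. The central charge on $\Lambda_v(Y)$ is constant along them, and hence so is $\rho$. By Lemma \ref{lem:unique} the $n$ flows commute. Their composite is a continuous semiflow $\Phi_t$, $t\geq0$, with
\[
\rho\circ\Phi_t=\rho,\qquad Z_{\Phi_t\sigma}=Z_\sigma\circ e_t,\qquad e_t=\textstyle\prod_k(1-it\ell_k).
\]
Call $\sigma$ \emph{large} if $\|Z\circ\ell_k\|_\sigma\leq\frac14$ for all $k$. By Lemma \ref{lem:flow}, $\Phi_4\sigma$ is always large.

\begin{defn}
A point $\tau\in\Stab_v(Y)$ is \emph{tame} if for every $B\in\Db(Y)$ there is a constant $\beta$ such that $m_\tau(F\otimes B)\leq\beta\,m_\tau(F)$ for all $F\in\cD_v$.
\end{defn}
By (S3), tameness depends only on the connected component, and $\beta$ can be chosen uniformly on its compact subsets.

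\begin{lemma}\label{lem:bound}
Let $\Sigma$ be a compact subset of a tame component, and fix a norm on $\Kn(Y)_\C$. There is a constant $\beta$ such that
\[
\|Z\circ g\|_\sigma\leq\beta\|g\|
\]
for all $g\in\Kn(Y)_\C$ and all large $\sigma=(Z,\cP)\in\rho^{-1}(\Sigma)$.
\end{lemma}
\begin{proof}
Let $\cT$ consist of the $B\in\Db(Y)$ for which $m_\sigma(F\otimes B)/m_\sigma(F)$ is bounded, uniformly in $0\neq F\in\Db(Y)$ and in large $\sigma\in\rho^{-1}(\Sigma)$. It suffices to prove that $\cT=\Db(Y)$. By (S1), $\cT$ is a thick subcategory. It is also closed under tensor products.

Let $L=\pi_k^*\cO(\pm y)$, which has class $1\pm\ell_k$. As $\sigma$ is large, (S2) gives $\sigma'$ with central charge $Z\circ(1\pm\ell_k)$, with $\rho(\sigma')=\rho(\sigma)$ and $m_{\sigma'}\leq2m_\sigma$. Transporting $\sigma$ by $-\otimes L^{-1}$ gives the same central charge and the same restriction, so it gives $\sigma'$ by Lemma \ref{lem:unique}. Thus $m_\sigma(F\otimes L)\leq2m_\sigma(F)$, and $L\in\cT$.

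Taking cones and tensor products, we get $\pi^*\cO_y\in\cT$ for all $y\in A$. Since $F\otimes\pi^*\cO_y$ is vertical, tameness gives $B\otimes\pi^*\cO_y\in\cT$ for every $B$. By \cite[Theorem 3.15]{Tho97}, $\cT$ then contains every object supported on $\pi^{-1}(y)$.

Put $U=Y\setminus\pi^{-1}\pi(\Gamma)$. We have shown that $\cT$ contains the kernel of the Verdier quotient $\Db(Y)\to\Db(U)$. As $U$ is quasi-finite over $A$, the line bundle $\bigotimes_k\pi_k^*\cO(y_k)$ is ample on $U$. Its powers lie in $\cT$ and generate $\Db(U)$ as a thick subcategory. Hence $\cT=\Db(Y)$.
\end{proof}

\subsection{Lifting vertical families}

\begin{lemma}\label{lem:lift}
Let $\cS$ be a tame component of $\Stab_v(Y)$, and let $D$ be a finite CW complex. Let $\sigma\colon D\to\Stab(Y)$ be continuous, and let $\tau_s\colon D\to\cS$, $s\in[0,1]$, be a homotopy with $\tau_0=\rho\sigma$. Let $W_s\colon D\to\Hom(\Kn(Y),\C)$ be a homotopy that extends the central charges of $\tau_s$ and starts at those of $\sigma$. Then for $t\gg0$ there is a homotopy $\sigma_s$ with $\sigma_0=\Phi_t\sigma$, with $\rho\sigma_s=\tau_s$, and with central charges $W_s\circ e_t$.
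\end{lemma}
\begin{proof}
The pairing $\chi(uv)$ on $\Kn(Y)_\C$ is perfect, so $W_s(v)=\chi(u_sv)$ for a continuous family of classes $u_s$. The rank of $u_s$ is $W_s(p)\neq0$, so $u_s$ is a unit. Take $\beta$ from Lemma \ref{lem:bound} for the image of the homotopy $\tau_s$. Choose $\epsilon>0$ such that $\|u_{s'}u_s^{-1}-1\|\leq1/(4\beta)$ on $D$ whenever $|s'-s|\leq\epsilon$.

Suppose that the lift has been constructed on $[0,s]$ for some $t$. Applying $\Phi_4$ and replacing $t$ by $t+4$, we may assume that $\sigma_s$ is large. We have
\[
W_{s'}\circ e_t=(W_s\circ e_t)\circ(u_{s'}u_s^{-1}).
\]
So Lemma \ref{lem:bound} and (S2) extend the lift to $s'\leq\min(s+\epsilon,1)$. The extension restricts to $\tau_{s'}$ by uniqueness of path lifting in $\Stab_v(Y)$. As $\epsilon$ is independent of $t$, finitely many steps suffice.
\end{proof}

\begin{theorem}\label{thm:vertical}
Let $\cS$ be a tame component of $\Stab_v(Y)$ with $\rho^{-1}(\cS)\neq\emptyset$.
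\begin{enumerate}
\item Let $\tau\in\cS$, and let $W$ extend its central charge to $\Kn(Y)$. For $t\gg0$ there is $\sigma\in\rho^{-1}(\tau)$ with central charge $W\circ e_t$.
\item The set $\rho^{-1}(\cS)$ is a connected component of $\Stab(Y)$, and $\rho\colon\rho^{-1}(\cS)\to\cS$ is a homotopy equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Lemma \ref{lem:lift} with $D$ a point.

For (2), let $k\geq1$, and take maps $f\colon S^{k-1}\to\rho^{-1}(\cS)$ and $\tau\colon D^k\to\cS$ with $\tau|_{S^{k-1}}=\rho f$. The extensions of a vertical central charge form an affine space. So we can choose continuous extensions $W$ over $D^k$ that agree on $S^{k-1}$ with the central charges of $f$. Use (1) at the centre of the disc, and then Lemma \ref{lem:lift} along the radii. This gives a lift of $\tau$ with central charges $W\circ e_t$, for some $t$. By Lemma \ref{lem:unique}, its restriction to $S^{k-1}$ is $\Phi_tf$, which is homotopic to $f$ inside the fibres of $\rho$.

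Hence $\rho^{-1}(\cS)\to\cS$ is a weak homotopy equivalence. In particular, the open and closed set $\rho^{-1}(\cS)$ is connected. Both spaces are metrizable manifolds, so Whitehead's theorem applies.
\end{proof}

\section{Stability conditions on a reducible conic}

\subsection{Algebraic stability conditions}

\begin{defn}
A \emph{negative conic} in $Y$ is a curve $C\cup C'$, made of two smooth rational curves meeting in one node, whose normal bundle $\cN$ satisfies
\[
H^0(\cN|_C)=H^0(\cN|_{C'})=0,\qquad \deg\cN|_C\leq-3 .
\]
\end{defn}
By adjunction, the last condition means $\deg\omega_Y|_C\geq2$. From now on $\Gamma$ is a disjoint union of negative conics. Fix one of them, and let $\cD_{C\cup C'}\subset\Db(Y)$ be the category of objects supported on it. Let $M$ be the line bundle of bidegree $(-2,-1)$ on $C\cup C'$, and put
\[
S=M|_C=\cO_C(-2),\qquad S'=M|_{C'}=\cO_{C'}(-1),\qquad T=M[1].
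\]
With $c=[\cO_C(-1)]$ and $c'=[\cO_{C'}(-1)]$, we have
\begin{equation}\label{eq:classes}
[S]=c-p,\qquad[S']=c',\qquad[T]=2p-c-c'.
\end{equation}

\begin{lemma}\label{lem:heart}
The objects $S,S',T$ are the simple objects of a bounded heart $\cA\subset\cD_{C\cup C'}$ of finite length, and $\dim\Ext^1(S,T)\geq3$.
\end{lemma}
\begin{proof}
Let $\iota$ be the inclusion of the conic. The cohomology sheaves of $\iota^!\iota_*M$ are $M\otimes\bigwedge^k\cN$. The conic is Gorenstein and $S$ is Cohen--Macaulay, so $\RHom_{C\cup C'}(S,M)=\cO_C(-1)$. Therefore
\[
\mathcal Ext^k_Y(S,M)=\textstyle\bigwedge^k\cN|_C\otimes\cO_C(-1).
\]
It follows that $\Hom(S,M)=\Ext^1(S,M)=0$. Also, $\Ext^2(S,M)$ contains $H^1(\cN|_C(-1))$, which has dimension $-\deg\cN|_C\geq3$. In the same way, $\Hom(S',M)=\Ext^1(S',M)=0$. Thus the only morphisms of degree $\leq0$ among $S,S',T$ are the scalar endomorphisms.

The kernels of $M\to S$ and $M\to S'$ are $\cO_{C'}(-2)$ and $\cO_C(-3)$. So the triangulated category generated by $S,S',T$ contains two consecutive line bundles on each component. By d\'evissage it is $\cD_{C\cup C'}$. The extension closure of such a collection is a bounded heart with these simple objects \cite{AN09}.
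\end{proof}

We normalize central charges by $Z(p)=1$ and record them by the pair $z=(Z(c),Z(c'))\in\C^2$. Let $\Theta\subset\C^2$ be the open set where some $\R$-linear functional on $\C$ is positive on $Z(S)$, $Z(S')$ and $Z(T)$. By \eqref{eq:classes}, the set $\Theta$ \emph{does not depend on $Y$ or on the conic}. Since the three values add up to $1$, the functional can be taken to be $\Re+\theta\Im$ with $\theta\in\R$. Thus $\Theta$ is a union of convex sets, each containing the point where all three values are $\frac13$. In particular it is connected.

For $z\in\Theta$, let $\tau^{\mathrm{alg}}_z$ be the stability condition on $\cD_{C\cup C'}$ defined by $Z$ and $\cA$, with the phases of objects of $\cA$ taken in $(-1,1)$. It depends continuously on $z$.

\begin{lemma}\label{lem:kronecker}
Let $z\in\Theta$ satisfy $\Im Z(S)>0>\Im Z(T)$. For all positive integers $a,b$ with $1\leq a/b\leq\frac52$, there is a $\tau^{\mathrm{alg}}_z$-semistable object of class $a[S]+b[T]$. It can be chosen independently of $z$.
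\end{lemma}
\begin{proof}
Extensions $0\to T^{b}\to F\to S^{a}\to0$ are representations of the Kronecker quiver with $\dim\Ext^1(S,T)\geq3$ arrows, and the subobjects of $F$ in $\cA$ are the subrepresentations. Since $a^2+b^2-3ab<0$, the vector $(a,b)$ is a Schur root \cite{Kac80}. By \cite[Theorem 6.1]{Sch92}, every subrepresentation of a general representation has dimension vector $(a',b')$ with $a'b\leq ab'$. As the phase of $T$ is smaller than that of $S$, this representation is semistable.
\end{proof}

\subsection{Geometric stability conditions}
Let $\Geo\subset\C^2$ be the convex set where $\Im Z(c)<0$ and $\Im Z(c')<0$. For $z\in\Geo$, slope stability gives a stability condition $\tau^{\mathrm{geo}}_z$ on $\cD_{C\cup C'}$, continuous in $z$, for which $\cP(-1,0]$ is the category of sheaves.

\begin{lemma}\label{lem:overlap}
The point $z_*=(\frac43-i,\frac13-i)$ lies in $\Theta\cap\Geo$, and $\tau^{\mathrm{alg}}_{z_*}=\tau^{\mathrm{geo}}_{z_*}$.
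\end{lemma}
\begin{proof}
At $z_*$ we have $\Re Z=\frac13$ on $S$, $S'$ and $T$. For $\tau^{\mathrm{geo}}_{z_*}$, the sheaves $S$ and $S'$ are stable with phases in $(-\frac12,0)$. A nonzero subsheaf of $M$ has finite colength in $M$, $\cO_C(-3)$ or $\cO_{C'}(-2)$, so it has $\Re Z<0$. Hence $T\in\cP(0,\frac12)$. So $\cA\subset\cP(-\frac12,\frac12]$, and the two hearts are equal.
\end{proof}

Suppose that we choose an algebraic or a geometric stability condition on each conic of $\Gamma$, and that their central charges come from one homomorphism $\Lambda_v(Y)\to\C$. Declaring the points off $\Gamma$ stable of phase $0$, we get a point of $\Stab_v(Y)$. We call it the \emph{sum} of the local conditions.

\begin{lemma}\label{lem:tame}
A sum of algebraic stability conditions is tame.
\end{lemma}
\begin{proof}
The mass of a vertical object is comparable to the total length of its cohomology objects, taken in the hearts $\cA$ on the conics and in sheaves elsewhere. By (S1) it suffices to bound $m_\tau(F\otimes B)$ for simple $F$. There are finitely many simple objects on $\Gamma$. For $F=\cO_x$ with $x\notin\Gamma$, the mass is at most the total rank of a finite locally free resolution of $B$.
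\end{proof}

\subsection{Review: Stability conditions at large volume}

\begin{theorem}[{\cite{Li26}, \cite[Theorems 5.6 and 6.2]{LLL26}, \cite[Corollary B]{Che26}}]\label{thm:known}
Let $\iota\colon Y\to\mathbf P^e$ be a closed embedding, with hyperplane class $H$. For $a\gg0$ there is $\sigma^a=(Z,\cP)\in\Stab(Y)$ with
\[
Z(F)=-\int_{\mathbf P^e}\exp(-iaH)\,\mathrm{ch}(\iota_*F),
\]
for which all skyscraper sheaves are stable of phase $1$ and
\[
\cP(\phi)\otimes\cO_Y(\pm1)\subset\cP[\phi-1,\phi+1].
\]
\end{theorem}
Here $F$ is $\sigma^a$-semistable when $\iota_*F$ is semistable on $\mathbf P^e$. The last property holds on $\mathbf P^e$ (see \cite[\S6]{Li26} and \cite[\S2]{CF26}) and passes to $Y$ by the projection formula. The support property for all of $\Kn(Y)$ is the result of \cite{Che26}.

\begin{lemma}\label{lem:start}
Up to a shift, $\rho(\sigma^a)$ is a sum of geometric stability conditions.
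\end{lemma}
\begin{proof}
Note that $\Im Z>0$ on sheaves with one-dimensional support. It suffices to show that a vertical object $F\in\cP(\phi)$ with $0<\phi\leq1$ is a sheaf.

Let $D$ be a general hyperplane section. Then $F\otimes\cO_D$ has finite support, so it is both the cone of $F(-1)\to F$ and the cone of $F\to F(1)$. Hence it lies in $\cP[\phi,\phi+1]$. Its HN factors are the objects $\cH^j(F)|_D[-j]$, of phase $1-j$. So $\cH^j(F)$ has finite support unless $j=0$, or $j=-1$ and $\phi=1$. For $j\geq1$ there are no nonzero maps $F\to\cO_x[-j]$ or $\cO_x[j]\to F$. Looking at the highest and lowest cohomology sheaves, we find that $F$ is a sheaf if $\phi<1$. If $\phi=1$, then $F$ lies in degrees $-1$ and $0$, and $\cH^{-1}(F)$ has no zero-dimensional subsheaf.

Consequently, vertical semistable objects of phase $>1$ lie in negative degrees, and those of phase $<0$ lie in positive degrees. So every vertical sheaf lies in $\cP[0,1]$. If $\phi=1$, the triangle $\cH^0(F)[-1]\to\cH^{-1}(F)[1]\to F$ now gives $\cH^{-1}(F)\in\cP(0)$. Thus $\Im Z(\cH^{-1}(F))=0$, and $\cH^{-1}(F)=0$.
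\end{proof}

\section{Components of prescribed homotopy type}

\subsection{A domain of central charges}
Up to homotopy, $K$ is a finite simplicial complex. After barycentric subdivision it is a flag complex, say with vertices $1,\dots,m$. This means that
\begin{equation}\label{eq:flag}
K=\Big\{t\in\R^m_{\geq0}:\ \textstyle\sum_at_a=1,\ \ t_at_b=0\text{ for each non-edge }\{a,b\}\Big\}.
\end{equation}
Let $V$ be the $\Q$-vector space with basis $q,w_1,w'_1,\dots,w_m,w'_m$, and put
\[
\Lambda=\Q p\oplus V,\qquad\mathbb A=\{Z\in\Hom(\Lambda,\C):Z(p)=1,\ Z(q)=i\}\cong\C^{2m}.
\]

\begin{prop}\label{prop:domain}
There are a bounded open set $\Omega\subset\mathbb A$ homotopy equivalent to $K$, and finitely many pairs $s_j\in V-p$, $u_j\in V\setminus\{0\}$, with the following properties. Put
\[
\delta_j(Z)=\Im\big(Z(s_j)\overline{Z(u_j)}\big)\big/\Im Z(s_j).
\]
\begin{enumerate}
\item On $\overline\Omega$ we have $\Im Z(s_j)>2|Z(u_j)|$ and $\delta_j<1$ for all $j$.
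\item All $\delta_j$ are positive on $\Omega$, and at each point of $\partial\Omega$ some $\delta_j$ vanishes.
\item For $Z\in\overline\Omega$ and $\theta\in\R$, the real functional $Z^\theta=\Re Z+\theta\Im Z$ satisfies $|Z^\theta(s_j)|>2|Z^\theta(u_j)|$ for some $j$.
\item The vectors $c_j=s_j+p$ and $c'_j=c_j-u_j$ span $V$, and some $h\in V^*$ is positive on all of them.
\end{enumerate}
\end{prop}
\begin{proof}
Where $\Re Z(s)<0<\Im Z(s)$, define
\[
f_{s,u}(Z)=\frac{\Im\big(Z(s)\overline{Z(u)}\big)}{-\Re Z(s)}
=\Im Z(u)-\frac{\Im Z(s)}{\Re Z(s)}\Re Z(u).
\]
On $\mathbb A$ we have $f_{s,u+\eta q}=f_{s,u}+\eta$. For $s=\mu q-p$ with $\mu>0$, the function $f_{s,u}=\Im Z(u)+\mu\Re Z(u)$ is affine. Consider the following pairs $(s,u)$, for $1\leq a\leq m$:
\begin{gather*}
(q-p,\pm w_a),\qquad(2q-p,\pm w'_a),\qquad\big(3q-p,\pm(w_a-2w'_a)\big),\\
(3q-p,w'_a),\qquad\big(3q-p,\pm(w'_1+\dots+w'_m-q)\big).
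\end{gather*}
Let $\Pi_\eta\subset\mathbb A$ be the compact polytope where the corresponding affine functions are all $\geq-\eta$. Then $\Pi_0$ is the simplex
\[
Z(w_a)=t_a(1-i),\qquad Z(w'_a)=t_a(1-2i),\qquad t_a\geq0,\qquad\textstyle\sum_at_a=1 .
\]
For each non-edge $\{a,b\}$ with $a<b$, add the pair $(s,u)=(q-p-w'_a,-w_b)$. On $\Pi_0$ it satisfies
\[
Z(s)=-(1+t_a)+i(1+2t_a),\qquad f_{s,u}=-\frac{t_at_b}{1+t_a}.
\]
Denote the pairs in the whole list by $(s_j,u^0_j)$. Choose $\eta_0>0$ such that $\Re Z(s_j)<0<\Im Z(s_j)$ on $\Pi_{\eta_0}$ for all $j$.

The function $f=\max_j(-f_{s_j,u^0_j})$ on $\Pi_{\eta_0}$ is continuous, semialgebraic and nonnegative. By \eqref{eq:flag} its zero set is $K$. There is a triangulation of $\Pi_{\eta_0}$ in which $f$ is affine on each simplex \cite[Theorem 4.5]{Cos00}. Let $\eta\in(0,\eta_0)$ be rational and smaller than all nonzero values of $f$ at vertices. Then $\Omega=\{f<\eta\}$ is open in $\mathbb A$ and deformation retracts onto $K$.

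Put $u_j=\epsilon(u^0_j+\eta q)$ for a small rational $\epsilon>0$. Then $\delta_j$ is a positive multiple of $f_{s_j,u_j^0}+\eta$, which gives (2). Property (1) holds for small $\epsilon$ by compactness. So does (3), because $|Z^\theta(u_j)|\leq(1+|\theta|)|Z(u_j)|$, while
\[
\max\big(|Z^\theta(q-p)|,|Z^\theta(2q-p)|\big)=\max(|\theta-1|,|2\theta-1|)\geq\tfrac15(1+|\theta|).
\]
The span in (4) contains $q$ and all $u_j$, so it is $V$. For $h$, take a rational approximation of $\Im Z|_V$ at a point of $\Omega$.
\end{proof}

For $Z\in\Hom(\Lambda,\C)$ with $Z(p)=1$, put $z_j(Z)=(Z(c_j),Z(c'_j))$. For a conic with classes $(c,c')=(c_j,c_j')$, formula \eqref{eq:classes} reads
\begin{equation}\label{eq:simples}
[S]=s_j,\qquad[S']=p+s_j-u_j,\qquad[T]=u_j-2s_j .
\end{equation}
Let $\Omega^+$ be the set of all $\alpha\circ Z$ with $Z\in\Omega$, $\alpha\in\mathrm{GL}_2^+(\R)$ and $\alpha(1)=1$. It is open in $\{Z:Z(p)=1\}$. It is homeomorphic to $\mathbb H\times\Omega$, where $\alpha(i)$ is the coordinate in the upper half-plane $\mathbb H$.

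\begin{lemma}\label{lem:inTheta}
For $Z\in\Omega^+$ and all $j$, we have $z_j(Z)\in\Theta$ and $\Im Z(s_j)>0>\Im Z(u_j-2s_j)$.
\end{lemma}
\begin{proof}
Both statements are unchanged by $\alpha$, so let $Z\in\Omega$. The inequalities follow from property (1). The functional $\zeta\mapsto\Im(Z(s_j)\bar\zeta)/\Im Z(s_j)$ takes the values $0$, $1-\delta_j$ and $\delta_j$ on the charges of the classes \eqref{eq:simples}. Adding a small positive multiple of $\Im$ makes all three values positive.
\end{proof}

We now make three choices, \emph{before} constructing the variety. Fix $Z_0\in\Omega$ and write $z_j=z_j(Z_0)$. Choose paths $\gamma_j\colon[0,1]\to\Theta$ from $z_j$ to $z_*$. Choose an integer $N\geq2$ so large that
\begin{equation}\label{eq:N}
z_j-\frac{\gamma_j(t)-z_j}{N-1}\in\Theta\qquad\text{for all $j$ and all }t\in[0,1].
\end{equation}

\subsection{The variety}
Let $E$ be an elliptic curve. Let $G\subset E$ be a cyclic subgroup of order $N$, acting on $E^n$ by translation on the first factor. Let $\Gamma=\coprod_j\Gamma_j$ be an abstract disjoint union of reducible conics $\Gamma_j=C_j\cup C'_j$. Write $\mathcal C$ for its set of irreducible components, and put $c(C_j)=c_j$ and $c(C'_j)=c'_j$. Define
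\[
\mathcal B=\Big\{d\in\Q^{\mathcal C\times G}:\ \text{for some }\xi\in V^*,\ \ \textstyle\sum_{g\in G}d(C,g)=\xi(c(C))\text{ for all }C\in\mathcal C\Big\}.
\]

\begin{prop}\label{prop:variety}
There are a smooth projective $n$-fold $X\supset\Gamma$ with $\omega_X$ ample and a morphism $\pi\colon X\to E^n/G$ with the following properties.
\begin{enumerate}
\item Each $\Gamma_j$ is a negative conic, $\pi(\Gamma)=\{0\}$, and $\pi$ is quasi-finite outside $\Gamma$.
\item The \'etale $G$-cover $\widetilde X=X\times_{E^n/G}E^n$ is connected. The vectors of degrees of $\Q$-divisors on the lifted curves $gC\subset\widetilde X$ form exactly the space $\mathcal B$.
\item There is an isomorphism $\Lambda_v(X)_\Q\cong\Lambda$ that fixes $p$ and sends $[\cO_C(-1)]$ to $c(C)$.
\end{enumerate}
\end{prop}
\begin{proof}
The space $\mathcal B$ contains the positive vector $(C,g)\mapsto h(c(C))$. So it is spanned by positive integer vectors $d^1,\dots,d^r$. A line bundle of positive multidegree on $\Gamma$ is very ample. Hence, for $e$ large, there are embeddings $\varphi_{k,g}\colon\Gamma\to\mathbf P^e$ of degree $d^k(C,-g)$ on each component $C$. Together they embed $\Gamma$ in $P=\prod_{k,g}\mathbf P^e$, which we identify with $P\times\{0\}\subset P\times E^n$.

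Let $G$ act on $P$ by $(g'y)_{k,g}=y_{k,g-g'}$, and diagonally on $P\times E^n$. The hyperplane class of the factor $(k,g)$ has degree $d^k(C,g'-g)$ on $g'C$. Since $\mathcal B$ is invariant under $G$, the degree vectors of $\Q$-divisors on $P\times E^n$ form exactly $\mathcal B$. The quotient $\overline P=(P\times E^n)/G$ is smooth and projective. It contains $\Gamma$, and it is a bundle over $E^n/G$ with fibre $P$.

Fix a very ample line bundle on $\overline P$. Cut $\overline P$ successively by $\dim P$ general hypersurfaces containing $\Gamma$, each of sufficiently large degree $d$, and call the result $X$. Every stage is smooth by \cite{KA79}, since $\Gamma$ is a nodal curve and the variety being cut has dimension at least $4$. By adjunction, $\omega_X$ is ample and has degree at least $2$ on each $C_j$.

Two dimension counts complete (1). At a given stage, choose $d_0$ such that $I_\Gamma(d_0)$ is globally generated. First, let $W$ be a positive-dimensional irreducible component of a fibre over $E^n/G$, with $W\not\subset\Gamma$. Take a section of $I_\Gamma(d_0)$ that does not vanish on $W$, and multiply it by forms of degree $d-d_0$. This shows that vanishing on $W$ imposes at least $d-d_0+1$ conditions on $H^0(I_\Gamma(d))$. Each fibre has finitely many components, and the base has dimension $n$. So for $d\gg0$ a general hypersurface contains no such $W$. After $\dim P$ steps, the fibres outside $\Gamma$ are finite.

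Second, let $\nu$ be a nonzero section of $\cN_{\Gamma/\overline P}|_C$, where $C\in\mathcal C$. By the same multiplication, the map $H^0(I_\Gamma(d))\to H^0(\cO_{\overline P}(d)|_C)$ given by differentiating along $\nu$ has rank at least $d-d_0+1$. The sections $\nu$ lie in a fixed finite-dimensional space. So a general first hypersurface is tangent to none of them, and $H^0(\cN_{\Gamma/X}|_C)=0$. This proves (1).

The variety $\widetilde X$ is obtained from $P\times E^n$ by taking successive smooth ample divisors, and $n\geq3$. By the Lefschetz theorem it is connected, and $\Pic(P\times E^n)\cong\Pic(\widetilde X)$. This gives (2).

By pullback and norm, the degree vectors of $\Q$-divisors on $X$ are exactly the vectors $C\mapsto\xi(c(C))$ with $\xi\in V^*$. The numerical class of a vertical object is determined by its Euler characteristic and its numerical curve class. As the $c(C)$ span $V$, we obtain (3).
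\end{proof}

Since $E^n/G=(E/G)\times E^{n-1}$, Sections 1 and 2 apply to both $X$ and $\widetilde X$.

\subsection{A component of vertical stability conditions}
For $Z\in\Omega^+$, let $\tau_Z\in\Stab_v(X)$ be the sum of the conditions $\tau^{\mathrm{alg}}_{z_j(Z)}$ on the conics $\Gamma_j$. It is defined by Lemma \ref{lem:inTheta} and Proposition \ref{prop:variety}(3). Using the standard action of $\C$, put
\[
\cS=\C\cdot\{\tau_Z:Z\in\Omega^+\}.
\]

\begin{prop}\label{prop:component}
The set $\cS$ is a tame connected component of $\Stab_v(X)$, homeomorphic to $\C\times\mathbb H\times\Omega$.
\end{prop}
\begin{proof}
The map $\C\times\Omega^+\to\Stab_v(X)$ is a local homeomorphism by (S2). It is injective, because the phase and mass of a point off $\Gamma$ recover the first coordinate. So $\cS$ is open and connected, and has the stated homeomorphism type. It is tame by Lemma \ref{lem:tame}. We must show that it is closed.

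Let $\tau$ be a limit of points of $\cS$. Their first coordinates converge, so after acting by $\C$ we may assume that $\tau=\lim_k\tau_{Z_k}$. Let $Z$ be its central charge. By Lemmas \ref{lem:kronecker} and \ref{lem:inTheta} and by (S3), there are $\tau$-semistable objects of class $as_j+b(u_j-2s_j)$ whenever $1\leq a/b\leq\frac52$. The inequality in the support property passes to limits of rays, and $s_j,u_j$ are linearly independent. Hence
\begin{equation}\label{eq:wall}
Z(u_j)\neq\kappa Z(s_j)\qquad\text{for all $j$ and all real $\kappa$ with }|\kappa|\leq\tfrac12 .
\end{equation}

Write $Z_k=\alpha_k\circ Z'_k$ with $Z'_k\in\Omega$. The maps $\alpha_k$ converge to an $\R$-linear map $\alpha$, since $\alpha_k(1)=1$ and $\alpha_k(i)=Z_k(q)$. As $\Omega$ is bounded, we may assume that $Z'_k\to Z'\in\overline\Omega$. Then $Z=\alpha\circ Z'$.

If $\alpha$ is singular, then $\theta=\alpha(i)$ is real and $Z=(Z')^\theta$. Proposition \ref{prop:domain}(3) then contradicts \eqref{eq:wall}. If $Z'\in\partial\Omega$, then $\delta_j(Z')=0$ for some $j$. So $Z'(u_j)=\kappa Z'(s_j)$ with $\kappa$ real, and $|\kappa|<\frac12$ by Proposition \ref{prop:domain}(1). This also contradicts \eqref{eq:wall}. Therefore $Z\in\Omega^+$, and $\tau=\tau_Z\in\cS$.
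\end{proof}

\subsection{Extension to the derived category}

\begin{prop}\label{prop:exist}
There is $\sigma\in\Stab(X)$ with $\rho(\sigma)=\tau_{Z_0}$.
\end{prop}
\begin{proof}
We work on $\widetilde X$. By Proposition \ref{prop:variety}(2), charges $z_{j,g}\in\C^2$ on the conics $g\Gamma_j$ come from a homomorphism $\Lambda_v(\widetilde X)\to\C$ if and only if there is $\xi\in\Hom(V,\C)$ with
\begin{equation}\label{eq:sum}
\textstyle\sum_{g\in G}z_{j,g}=\big(\xi(c_j),\xi(c'_j)\big)\qquad\text{for all }j.
\end{equation}
Let $\tilde\tau\in\Stab_v(\widetilde X)$ be the sum of the algebraic conditions with $z_{j,g}=z_j$. It is $G$-invariant and tame. We join it to the restriction of a large volume stability condition in four steps, each of which preserves \eqref{eq:sum}.

\begin{enumerate}
\item Move $z_{j,0}$ along $\gamma_j$, and move each $z_{j,g}$ with $g\neq0$ along the path in \eqref{eq:N}. All local conditions stay algebraic, and the sums are constant. At the end $z_{j,0}=z_*$, so the conditions with $g=0$ are geometric by Lemma \ref{lem:overlap}.
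\item Move $z_{j,0}$ linearly in $\Geo$ to $z_*-iR\,(h(c_j),h(c'_j))$, where $R>0$ is chosen in the next step. This changes $\xi$ by multiples of $h$.
\item Move each $z_{j,g}$ with $g\neq0$ to $z_*$ along a path in $\Theta$ that is independent of $R$. Adjust $z_{j,0}$ to keep the sums constant. For $R$ large, $z_{j,0}$ stays in $\Geo$. At the end all local conditions are geometric.
\item Move linearly, inside the convex set of geometric charges satisfying \eqref{eq:sum}, to the sum provided by Lemma \ref{lem:start}.
\end{enumerate}

So the component of $\tilde\tau$ is tame and meets the image of $\rho$. Choose a $G$-invariant extension $W$ of its central charge to $\Kn(\widetilde X)$. Theorem \ref{thm:vertical}(1) gives $\tilde\sigma=(W\circ e_t,\widetilde\cP)$ with $\rho(\tilde\sigma)=\tilde\tau$. The classes $\ell_k$ are $G$-invariant, so $\tilde\sigma$ is $G$-invariant by Lemma \ref{lem:unique}.

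Let $\nu\colon\widetilde X\to X$ be the covering map. An invariant stability condition descends along $\nu$ (\cite[\S2.2]{Pol07}, \cite[Theorem 1.1]{MMS09}). Explicitly,
\[
\cP(\phi)=\{F:\nu^*F\in\widetilde\cP(\phi)\},\qquad Z(F)=\tfrac1N(W\circ e_t)(\nu^*F)
\]
define a stability condition $\sigma$ on $X$. It has the support property for $\Kn(X)$, because $\nu^*$ is injective on this group. If $F$ is supported on one conic or at one point, then $\nu^*F$ is the sum of $N$ disjoint copies of $F$. Hence $\rho(\sigma)=\tau_{Z_0}$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:main}
For every finite connected CW complex $K$ and every $n\geq3$, there is a smooth projective $n$-fold $X$ with $\omega_X$ ample such that a connected component of $\Stab(X)$ is homotopy equivalent to $K$.
\end{theorem}
\begin{proof}
Take $X$ from Proposition \ref{prop:variety}. By Propositions \ref{prop:component} and \ref{prop:exist}, $\cS$ is a tame component of $\Stab_v(X)$ that meets the image of $\rho$. By Theorem \ref{thm:vertical}, $\rho^{-1}(\cS)$ is a connected component of $\Stab(X)$, and
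\[
\rho^{-1}(\cS)\simeq\cS\cong\C\times\mathbb H\times\Omega\simeq K.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:groups}
Every finitely presented group is the fundamental group of a connected component of $\Stab(X)$ for some smooth projective threefold $X$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} to the two-dimensional complex of a finite presentation.
\end{proof}

\end{document}
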